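\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

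\title{Resurgence of perturbed Gaussian invariants\\ of knots and homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loop expansion of the colored Jones polynomial is a perturbed Gaussian. Each coefficient is quick to compute, but the series can diverge factorially. We prove that it is resurgent for every knot: at each point that is not a root of the Alexander polynomial, its Borel transform has an endless analytic continuation. We prove the same for the Ohtsuki series of every integral homology sphere and for the Dimofte--Garoufalidis series. For the Kashaev and Ohtsuki series, the singularities on all sheets lie over finitely many cosets of $4\pi^2\Z$. In these cases this establishes the analytic continuation predicted by Garoufalidis's resurgence conjecture. The proof writes the series as exponential integrals of growing dimension, and bounds the gradient of the phase from below uniformly in the dimension.
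\end{abstract}

\tableofcontents

\section{Introduction}

This paper rests on one idea: a divergent factor in a perturbed Gaussian can be traded for extra variables of integration. After enough such trades, any bounded part of the Borel plane is governed by a finite dimensional integral.

Stirling's series shows the mechanism. It is the expansion at $\theta=0$ of
\[
\int e^{-f(\theta)/h}\,d\theta,\qquad f(\theta)=e^\theta-1-\theta .
\]
Its Borel transform at $\xi$ is obtained from an integral over an arc whose ends satisfy $f=\xi$. When $\xi$ moves, the ends move with speed $1/|f'|$. This speed stays bounded while $\xi$ keeps away from $2\pi i\Z$, so the Borel transform continues along every path that misses $2\pi i\Z$. A quantum factorial contains infinitely many Stirling series, one for each zero of $\sinh$. We give a variable to finitely many of them, and show that the bound on the speed does not depend on how many we take.

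Our main application is to knots. Let $q=e^h$, let $\Delta_K$ be the Alexander polynomial of a knot $K$, and let $J_{K,N}$ be its $N$-colored Jones polynomial, normalized to be $1$ on the unknot. By \cite{BG,Ro} there are Laurent polynomials $P_0=1,P_1,P_2,\dots$ such that the \emph{loop expansion}
\begin{equation}\label{eq.loop}
J_K(T,h)=\sum_{n=0}^\infty\frac{P_n(T)}{\Delta_K(T)^{2n+1}}\,h^n
\end{equation}
satisfies $J_K(e^{Nh},h)=J_{K,N}(e^h)$. Bar-Natan and van der Veen \cite{BV} showed that the underlying universal invariant is a perturbed Gaussian, computable in polynomial time at each order; see also \cite{Bo}. We ask what all the orders together define.

The expected answer is a resurgent function. Garoufalidis \cite{Ga} conjectured that the Borel transforms of perturbative Chern--Simons invariants extend to multivalued functions, with singularities at the Chern--Simons invariants of complex flat connections. For $SU(2)$ the basic cases are the Kashaev series $J_K(1,h)$ of a knot and the Ohtsuki series of an integral homology sphere. We prove the following.
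\begin{itemize}
\item For every knot $K$ and every $T\neq0$ with $\Delta_K(T)\ne0$, the series $J_K(T,h)$ is resurgent (Theorem \ref{thm.knot}).
\item The Borel transform of the Kashaev series of any knot, and of the Ohtsuki series of any integral homology sphere, is a multivalued holomorphic function on the complement of finitely many cosets of $4\pi^2\Z$ (Theorems \ref{thm.knot} and \ref{thm.sphere}).
\item The series of \cite{DG}, attached to nondegenerate solutions of gluing equations, are resurgent (Theorem \ref{thm.flat}).
\end{itemize}
We locate the possible singularities as dilogarithm values at solutions of explicit equations, degenerate solutions included. We do not prove that they all come from flat connections, and we do not prove Borel summability.

To our knowledge the best general result so far is that of Garoufalidis and L\^e \cite{GL}: the Borel transforms of the Kashaev and Ohtsuki series converge near $0$. Endless continuation was known in families with explicit formulas, such as torus knots and Seifert spaces \cite{CG,GMP,AM}. Among hyperbolic knots, Fantini and Wheeler \cite{FW} treated the one dimensional state integrals of $4_1$ and $5_2$, and the towers of singularities were observed numerically in \cite{GGM,GGMW}. For fibered knots one can instead try to resum \eqref{eq.loop} as a series in $T$, see \cite{Pa}. That is a different problem.

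Several ingredients are borrowed. Continuing Borel transforms along thimbles is the method of Pham \cite{Ph}, and its use in Chern--Simons theory is advocated in \cite{Wi,KS}. Lower bounds on gradients are a standard way to control behaviour at infinity \cite{Br}. A single quantum dilogarithm is treated in \cite{GK}. Flows on graphs and derivatives of inverse determinants were used for the colored Jones polynomial in \cite{Ro,GLo,HuL}. The new step is the uniform bound of Lemma \ref{lem.gradient}, which needs no hypothesis on the other critical points.

Sections \ref{sec.borel} to \ref{sec.resurgence} contain no knots. They introduce a class of integrals and prove that all its members are resurgent. Sections \ref{sec.flows} and \ref{sec.tangles} connect the universal $\mathfrak{sl}_2$ invariant to this class, and Section \ref{sec.main} collects the consequences.

\section{Borel transforms of perturbed Gaussians}\label{sec.borel}

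The Borel transform of $\Phi=\sum_n\Phi_nh^n$ is $\hat\Phi(\xi)=\sum_n\Phi_n\xi^n/n!$. We use the same notation when the $\Phi_n$ are functions. Paths in the $\xi$-plane start at $0$, are piecewise smooth and are parametrized by arc length. A path \emph{avoids} a set $\Omega$ if it does not meet $\Omega\cup\{0\}$ after time $0$.

\begin{definition}{\bf (Resurgence, cf.\ \cite{CNP})}\\
A series $\Phi\in\C[[h]]$ is {\bf resurgent} if $\hat\Phi$ converges near $0$ and, for every $L>0$, there is a closed discrete set $\Omega_L\subset\C$ such that $\hat\Phi$ continues analytically along every path of length at most $L$ that avoids $\Omega_L$. It is {\bf resurgent of type $t\in\C$} if, for some finite set $\Xi$ and constant $C$, one can take
\[
\Omega_L=\Xi+4\pi^2\Z+\{2\pi i nt:\ n\in\Z,\ |n|\le C(1+L)\}.
\]
\end{definition}

For $t\in\pi i\Q$, type $t$ is the same as type $0$. Then $\hat\Phi$ is a multivalued function on the complement of finitely many cosets of $4\pi^2\Z$.

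Our series are formal Gaussian integrals. Let $W$ be holomorphic near a nondegenerate critical point $o\in\C^d$, and let $A(X,h)$ be a series in $h$ with coefficients holomorphic near $o$. A \emph{Morse chart of radius $\varrho$} is a system of holomorphic coordinates $s$, ranging over the ball $\|s\|<\varrho$, in which $W(o)-W=\sum_i s_i^2$. Write $A\,dX=\sum a_{\alpha,k}s^\alpha h^k\,ds$ and put
\[
\la Ae^{W/h}\ra=\sum_{\alpha,k}a_{\alpha,k}\,h^{k+|\alpha|/2}\int_{\R^d}s^\alpha e^{-|s|^2}ds\ \in\C[[h]].
\]
This is the usual Laplace expansion with the factor $h^{d/2}e^{W(o)/h}$ removed. Up to sign it does not depend on the chart, and it obeys integration by parts and Fubini's theorem. We write $\doteq$ for equality up to a nonzero constant.

For $|\xi|<\varrho^2$ let $\mathcal B_\xi$ be the real unit ball of the chart, multiplied by $\sqrt\xi$. Its boundary lies in the level $W(o)-W=\xi$.

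\begin{lemma}{\bf (Continuation along a thimble)}\label{lem.thimble}\\
Let $U\subset\C^d$ be open, with $d$ even. Suppose $W$ is holomorphic on $U$ with a Morse chart of radius $\varrho\le1$ at $o$, and $\hat A$ is holomorphic on $U\times\{|\xi|<M\}$, where $M\geq1$. Put $f=W(o)-W$ and $\Phi=\la Ae^{W/h}\ra$. Then $\hat\Phi$ converges for $|\xi|<\varrho^2$.

Let $\gamma$ be a path of length $L<M$, and let $0<r_0<\min(L,\varrho^2)$. Let $V$ be a smooth vector field of type $(1,0)$ on an open subset of $U$, with $Vf=1$. Suppose all solutions of $\dot X=\dot\gamma\,V(X)$ that start on $\p\mathcal B_{\gamma(r_0)}$ at time $r_0$ exist up to time $L$. Then $\hat\Phi$ continues analytically along $\gamma$.
\end{lemma}
\begin{proof}
Consider
\begin{equation}\label{eq.I}
I(\xi)=\int_{\mathcal B_\xi}\hat A\big(X,\xi-f(X)\big)\,dX .
\end{equation}
For $\xi>0$ and $|\alpha|$ even we have
\[
\int_{|s|^2\le\xi}s^\alpha\frac{(\xi-|s|^2)^k}{k!}\,ds=\frac{\xi^{m}}{m!}\int_{\R^d}s^\alpha e^{-|s|^2}ds,\qquad m=k+\frac{|\alpha|+d}{2}.
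\]
Indeed the left side is a multiple of $\xi^m$, and integrating against $e^{-\xi}$ gives the constant. So $I(\xi)=\sum_n\Phi_n\xi^{n+d/2}/(n+d/2)!$ for $|\xi|<\varrho^2$, and $\hat\Phi$ is a derivative of $I$.

For $r\ge r_0$, attach to $\mathcal B_{\gamma(r_0)}$ the tube swept out by its boundary up to time $r$. For $\xi$ near $\gamma(r)$, extend the tube by flowing over the segment from $\gamma(r)$ to $\xi$. The result is a compact chain with boundary in $f^{-1}(\xi)$, on which $|\xi-f|<M$. Use this chain in \eqref{eq.I}. The integrand is a form of type $(d,0)$, so it is killed by contraction with $\bar V$, and the integral is holomorphic in $\xi$. The form is also closed and vanishes on $f^{-1}(\xi)$. By Stokes' theorem the germs for nearby $r$ agree with each other, and the first one agrees with $I$.
\end{proof}

\section{Turning quantum factorials into integrals}\label{sec.factorials}

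Put $\{n\}=q^{n/2}-q^{-n/2}$ and $\{n\}!=\{1\}\cdots\{n\}$. For a holomorphic function $g(x)$ define, using the Bernoulli numbers,
\[
\Psi[g](x,h)=\exp\Big(\frac{g(x)}h+\frac{g'(x)}2+\sum_{n\ge1}\frac{B_{2n}}{(2n)!}\,g^{(2n)}(x)\,h^{2n-1}\Big).
\]
Clearly $\Psi[g_1+g_2]=\Psi[g_1]\Psi[g_2]$. Inside a formal integral, the term $g/h$ is counted as part of the phase. The case we need most is
\[
\Psi=\Psi[G],\qquad G(x)=\int_0^x\log\frac{\sinh(s/2)}{s/2}\,ds\qquad(|\im x|<2\pi).
\]
The function $G$ is odd and $G=O(x^3)$. So the Euler--Maclaurin formula gives
\begin{equation}\label{eq.qfact}
\{n\}!=h^n\,n!\;\Psi(nh,h)\quad\text{in }\Q[[h]].
\end{equation}

Let $\omega_m=2\pi im$. Set $a_m=\omega_m$ for $m\ne0$ and $a_0=1$, and define
\[
\phi_m(x,\tau)=(x+\omega_m)\tau-a_me^\tau+\omega_m,\qquad G_m(x)=(x+\omega_m)\log\frac{x+\omega_m}{a_m}-x .
\]
For $m\ne0$ we take the principal logarithm. In infinite sums the terms $m$ and $-m$ are taken together. The product formula for $\sinh$ says that $G=\sum_{m\ne0}G_m$. The tail $G_{>M}=\sum_{|m|>M}G_m$ is holomorphic for $|\im x|<2\pi(M+1)$.

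\begin{lemma}{\bf (Stirling)}\label{lem.stirling}\\
Let $\eps=\pm1$. The Laplace expansion of $\int e^{(1+\eps)\tau/2}e^{\eps\phi_m(x,\tau)/h}d\tau$ at $\tau=G_m'(x)$ equals $h^{1/2}\Psi[G_m](x,h)^\eps$, times a nonzero constant independent of $x$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq.theta}
\phi_m\big(x,G_m'(x)+\theta\big)=G_m(x)-(x+\omega_m)(e^\theta-1-\theta).
\end{equation}
Put $\mu=\eps(x+\omega_m)/h$. Stirling's formula reads
\[
\int e^{-\mu(e^\theta-1-\theta)}d\theta\sim\sqrt{2\pi/\mu}\,\exp\sum_{n\ge1}\frac{B_{2n}\,\mu^{1-2n}}{2n(2n-1)} .
\]
Inserting a factor $e^\theta$ changes the integrand only by a total derivative. Now use $G_m^{(2n)}=(2n-2)!\,(x+\omega_m)^{1-2n}$.
\end{proof}

Let $X=\C^a\times\C^b$. The map $\C^{a+b}\to X$ that exponentiates the first $a$ coordinates has dense image. By \emph{logarithmic coordinates} on $X$ we mean any affine coordinates on its source. The first $a$ coordinates are there because the critical point relevant to knots lies outside this dense image.

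\begin{definition}{\bf (Dilogarithmic integrals)}\label{def.dilog}\\
Fix $t\in\C$, signs $\eps_1,\dots,\eps_J$, an entire function $S$ on $X=\C^a\times\C^b$, and linear functions $\ell_1,\dots,\ell_J,\nu$ on $\C^b$. Assume there are logarithmic coordinates $(w_1,\dots,w_n,\tau_{10},\dots,\tau_{J0})$ in which $\ell_j$ and $\nu$ are rational linear forms in $w$, and
\[
S=Q(w)+\sum_j\eps_j\,\phi_0(\ell_j,\tau_{j0}),\qquad Q=Q_2+\pi i\rho+t\nu .
\]
Here $Q_2$ is a rational quadratic form and $\rho$ is a rational linear form. Let $o$ be a nondegenerate critical point of $W=S+\sum_j\eps_jG(\ell_j)$ with all $|\im\ell_j(o)|<2\pi$, and let $A$ be entire on $X\times\C$. We call
\[
\Phi=\Big\la A(\cdot,h)\,e^{S/h}\prod_j\Psi(\ell_j,h)^{\eps_j}\Big\ra
\]
a {\bf dilogarithmic integral} with parameter $t$.
\end{definition}

Fix such an integral until the end of Section \ref{sec.resurgence}. We make two harmless assumptions. First, $\dim X$ is even; otherwise add a variable, and add its square to $Q_2$. Second, either $t\notin\pi i\Q$, or $t=0$ and $\nu=0$; for $t\in\pi i\Q$ we can absorb $t\nu$ into $\pi i\rho$.

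For $M\ge2$ introduce new variables $\tau_{jm}$ with $0<|m|\le M$. Let $X_M\subset X\times\C^{2JM}$ be the open set where all $|\im\ell_j|<\pi M$, and define on it
\[
W_M=S+\sum_j\eps_j\Big(G_{>M}(\ell_j)+\sum_{0<|m|\le M}\phi_m(\ell_j,\tau_{jm})\Big).
\]

\begin{lemma}{\bf (Adding variables)}\label{lem.add}
\begin{enumerate}
\item $W_M$ has a critical point over $o$ with value $W(o)$. It has a Morse chart whose radius $\varrho\le1$ is independent of $M$, and which lies over a compact subset of $X$ independent of $M$.
\item At this point $\Phi\doteq\la A_Me^{W_M/h}\ra$, where $\hat A_M$ is holomorphic on $X_M\times\{|\xi|<M\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a small Morse chart for $W$, on which $|\im\ell_j|\le2\pi-\delta$. Write $\tau_{jm}=G_m'(\ell_j)+\theta_{jm}$. By \eqref{eq.theta},
\[
W_M=W-\sum_{j,m}s_{jm}^2,\qquad s_{jm}^2=\eps_j(\ell_j+\omega_m)(e^{\theta_{jm}}-1-\theta_{jm}).
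\]
Since $|\ell_j+\omega_m|\ge\delta$, we can solve for $\theta_{jm}$ on a disk in $s_{jm}$ whose radius does not depend on $m$. This proves part 1.

By Lemma \ref{lem.stirling} and Fubini's theorem we may take
\[
A_M=A\prod_j\Big(e^{-G_{>M}(\ell_j)/h}\,\Psi[G_{>M}](\ell_j,h)\Big)^{\eps_j}\prod_{j,\ 0<|m|\le M}e^{(1+\eps_j)\tau_{jm}/2}.
\]
We have $|B_{2n}|/(2n)!\le4(2\pi)^{-2n}$. By Cauchy's estimate on disks of radius $\pi M$, the coefficient of $h^k$ in $\log\Psi[G_{>M}]$ is therefore $O\big((k+1)!\,(2\pi^2M)^{-k}\big)$, locally uniformly on $X_M$. The series $\sum b_kh^k$ with $\sum|b_k|M^k/k!<\infty$ form a Banach algebra. So $A_M$ belongs to this algebra, locally uniformly, and part 2 follows.
\end{proof}

\section{The resurgence theorem}\label{sec.resurgence}

\begin{theorem}{\bf (Resurgence Theorem)}\label{thm.res}\\
Every dilogarithmic integral with parameter $t$ is resurgent of type $t$.
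\end{theorem}

The proof fills this section. We compare the almost critical points of $W_M$ with the solutions of a system of equations that does not involve $M$.

\subsection{One factorial}

Consider the curve $\Lambda_0\subset\C^2$ below, and the three curves obtained by deleting one term of its equation:
\[
\Lambda_0:\ e^p=e^{x/2}-e^{-x/2},\qquad\Lambda_1:\ e^p=e^{x/2},\qquad\Lambda_2:\ e^p=-e^{-x/2},\qquad\Lambda_3:\ e^{x}=1 .
\]
On $\Lambda_0$ define
\[
\kappa(x,p)=-\int_0^x\frac s2\coth\frac s2\,ds\ \in\C/4\pi^2\Z .
\]
This is well defined because the residues lie in $2\pi i\Z$. For $\re x>0$,
\begin{equation}\label{eq.kappa}
\kappa=\Li_2(e^{-x})-x\log(1-e^{-x})-\frac{x^2}4-\frac{\pi^2}6 .
\end{equation}
It follows that
\begin{equation}\label{eq.rules}
d\kappa=-x\,dp,\qquad\kappa(x+\alpha,p+\beta)=\kappa(x,p)-\alpha p\quad\text{for }\alpha,\beta\in4\pi i\Z .
\end{equation}

Each of $\Lambda_1,\Lambda_2,\Lambda_3$ is a union of parallel lines. The components of $\Lambda_0\cap\{|\re p|>1\}$ are graphs over half planes in $p$, and we call them \emph{ends}. Ends correspond bijectively to lines: on an end, $x$ differs from its value on the line by a convergent series in $e^{p}$ or $e^{-p}$ without constant term. Integrating $d\kappa=-x\,dp$, we see that on an end $\kappa$ is a polynomial in $p$ plus $O(e^{-|\re p|})$. We define $\kappa$ on the line to be this polynomial. Then \eqref{eq.rules} holds on all four curves.

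In logarithmic coordinates $W_M=Q(w)+\sum_j\eps_j\varphi_M(\ell_j,(\tau_{jm})_m)$, where
\[
\varphi_M(x,(\tau_m)_m)=G_{>M}(x)+\sum_{|m|\le M}\phi_m(x,\tau_m).
\]

\begin{lemma}{\bf (Forgetting $M$)}\label{lem.one}\\
There is an absolute constant $C$ with the following property. Suppose $|\im x|<\pi M$ and $\eta=(\sum_m|\p_{\tau_m}\varphi_M|^2)^{1/2}\le1$ at a point $(x,(\tau_m))$. Then there is $(x',p)\in\Lambda_0$ with
\[
|x-x'|\le C\eta,\qquad|\p_x\varphi_M-p|\le C\eta,\qquad|\varphi_M-\kappa(x',p)-px|\le C\eta ,
\]
where the last distance is measured in $\C/4\pi^2\Z$.
\end{lemma}
\begin{proof}
The derivatives are
\[
\delta_m:=\p_{\tau_m}\varphi_M=x+\omega_m-a_me^{\tau_m},\qquad\p_x\varphi_M=G_{>M}'(x)+\sum_m\tau_m .
\]
Suppose first that all $\delta_m$ vanish, and put $p=\p_x\varphi_M$. The product formula for $\sinh$ gives $(x,p)\in\Lambda_0$. Modulo $4\pi^2\Z$,
\[
\varphi_M-px=-x+\sum_{m\ne0}\big(\omega_m\log(1+x/\omega_m)-x\big).
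\]
The right side vanishes at $0$ and has derivative $-x\sum_{m\in\Z}(x+\omega_m)^{-1}=-\frac x2\coth\frac x2$. So it equals $\kappa$, which settles the case $\eta=0$.

In general choose $m_0$ with $|\im(x+\omega_{m_0})|\le\pi$. Then $|m_0|\le M$. For $m\ne m_0$ we have $|x+\omega_m|\ge\pi$, and $\sum_{m\ne m_0}|x+\omega_m|^{-2}$ is bounded by an absolute constant. For each $m\ne m_0$ subtract $\log(1-\delta_m/(x+\omega_m))$ from $\tau_m$. This makes $\delta_m$ zero. By the Cauchy--Schwarz inequality it changes $\p_x\varphi_M$ by $O(\eta)$, and by \eqref{eq.theta} it changes $\varphi_M$ by $O(\eta^2)$.

Now move $x$ along the segment to $x'=x-\delta_{m_0}$. Keep $\tau_{m_0}$ fixed, and adjust the other $\tau_m$ so that their $\delta_m$ stay zero. During this motion the total derivative of $\varphi_M$ with respect to $x$ is $\p_x\varphi_M$, and the second total derivative is
\[
\sum_{m\in\Z\setminus\{m_0\}}\frac1{x+\omega_m}=\frac12\coth\frac x2-\frac1{x+\omega_{m_0}} .
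\]
This is bounded by an absolute constant on the strip $|\im(x+\omega_{m_0})|\le\pi+1$. At $x'$ all $\delta_m$ vanish, so the first case and Taylor's formula finish the proof.
\end{proof}

\subsection{The critical equations and their degenerations}

Let $\cE$ be the affine subspace of points $P=(w,x_1,p_1,\dots,x_J,p_J)\in\C^{n+2J}$ with
\begin{equation}\label{eq.E}
x_j=\ell_j(w),\qquad dQ(w)+\sum_j\eps_jp_j\,d\ell_j=0 .
\end{equation}
For $\iota\in\{0,1,2,3\}^J$ put $Y_\iota=\C^n\times\prod_j\Lambda_{\iota_j}$ and $Z_\iota=Y_\iota\cap\cE$. On $Y_\iota$ define the \emph{action}
\[
\cA=Q(w)+\sum_j\eps_j\big(\kappa(x_j,p_j)+p_j\ell_j(w)\big)\ \in\C/4\pi^2\Z .
\]
By \eqref{eq.rules},
\begin{equation}\label{eq.dA}
d\cA=\Big(dQ+\sum_j\eps_jp_j\,d\ell_j\Big)+\sum_j\eps_j(\ell_j-x_j)\,dp_j .
\end{equation}

The homogeneous version of \eqref{eq.E} has rational coefficients. Let $\cE_0$ be its solution space, and let $\Gamma=\cE_0\cap(4\pi iD\Z)^{n+2J}$, where $D$ is a common denominator of $Q_2,\rho,\nu$. This is a cocompact lattice in the purely imaginary points of $\cE_0$, and it preserves $\cE$ and every $Y_\iota$. For $g=(w_g,\alpha_1,\beta_1,\dots)\in\Gamma$ we have
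\begin{equation}\label{eq.period}
\cA(P+g)=\cA(P)+t\,\nu(w_g),\qquad\nu(w_g)\in2\pi i\Z .
\end{equation}
To see this, expand using \eqref{eq.rules}. The terms that depend on $P$ cancel because $g\in\cE_0$. The remainder, apart from $t\nu(w_g)$, is $Q_2(w_g)+\pi i\rho(w_g)+\sum_j\eps_j\alpha_j\beta_j\in4\pi^2\Z$.

\begin{lemma}{\bf (Finitely many actions)}\label{lem.finite}\\
There is a finite set $\Sigma_0\subset\C^2$ such that all values of $(\cA,\nu)$ on the sets $Z_\iota$ lie in
\[
\Sigma=\Sigma_0+\Z\,(4\pi^2,0)+\Z\,(2\pi it,2\pi i).
\]
\end{lemma}
\begin{proof}
We may assume $\cE\neq\emptyset$. The quotient $\cE/\Gamma$ is an algebraic torus, and $e^{x_j/2}$, $e^{p_j}$, $e^\nu$ are invertible regular functions on it. So $Z_\iota/\Gamma$ is an algebraic set, and $Z_\iota$ has finitely many connected components modulo $\Gamma$. By \eqref{eq.period} it suffices to show that $\cA$ and $\nu$ are constant on each component. For $\cA$ this follows from \eqref{eq.dA}.

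Suppose $\nu$ is not constant on some component. Then $t\notin\pi i\Q$, and $e^\nu$ is nonconstant on an irreducible curve in $Z_\iota/\Gamma$. It has a zero or a pole at a puncture of the normalized curve. A loop around this puncture lifts to a path in $Z_\iota$ from some $P$ to $P+g$, with $\nu(w_g)\ne0$. As $\cA$ is constant along the path, \eqref{eq.period} gives $t\in\pi i\Q$. This is a contradiction.
\end{proof}

The degenerate curves were included for the sake of the next lemma.

\begin{lemma}{\bf (Almost solutions are near solutions)}\label{lem.near}\\
Let $P_k\in\C^n\times\Lambda_0^J$ satisfy \eqref{eq.E} up to errors that tend to $0$. After passing to a subsequence, there are $\iota$ and $P_k'\in Z_\iota$ with $P_k-P_k'\to0$ and $\cA(P_k)-\cA(P'_k)\to0$.
\end{lemma}
\begin{proof}
The equations are affine, so $\cE\ne\emptyset$ and $\dist(P_k,\cE)\to0$. By \eqref{eq.period} we may translate each $P_k$ by an element of $\Gamma$, and so assume that the imaginary parts are bounded. Pass to a subsequence along which each pair $(x_j,p_j)$ either converges in $\Lambda_0$ or goes to infinity in a fixed end.

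We now move $P_k$ three times, each time by $o(1)$. First we move each escaping pair onto the line of its end, keeping $p_j$ fixed. By the definition of $\kappa$ on the line, this changes $\cA$ by $o(1)$. Next we move each converging pair to its limit, along a short path in $\Lambda_0$. All points now lie in one affine subspace $\cE'$, a product of $\C^n$ with lines and points. Two affine subspaces at distance zero meet, and $\dist(P,\cE\cap\cE')\le C\dist(P,\cE)$ for $P\in\cE'$. So we can finally move along a short segment in $\cE'$ to a point $P_k'\in\cE\cap\cE'$.

During the last two moves the coefficients in \eqref{eq.dA} are $o(1)$. Hence these moves also change $\cA$ by $o(1)$.
\end{proof}

\subsection{Moving the thimble}

Let $D_1,D_2,\dots$ be the coordinate vector fields $\p_{w_i}$ and $\p_{\tau_{jm}}$, for $|m|\le M$. They are constant combinations of fields $z\p_z$ on $\C^a$ and constant fields in the other variables. So they extend holomorphically to all of $X_M$. Put $\|\nabla W_M\|^2=\sum_k|D_kW_M|^2$.

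\begin{lemma}{\bf (Uniform gradient bound)}\label{lem.gradient}\\
For every $\delta>0$ there is $\eta>0$, independent of $M$, such that $\|\nabla W_M\|\ge\eta$ at every point of $X_M$ where $\dist\big((W_M,\nu),\Sigma\big)>\delta$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such points, with $M$ allowed to vary, along which $\|\nabla W_M\|\to0$. By density we may assume that they have logarithmic coordinates. Apply Lemma \ref{lem.one} for each $j$, with $x=\ell_j(w)$. The $w$-derivative of $W_M$ is $dQ+\sum_j\eps_j\,\p_x\varphi_M\,d\ell_j$. So we obtain points $P_k\in\C^n\times\Lambda_0^J$, with the same $w$, that satisfy \eqref{eq.E} up to $o(1)$ and have $\cA(P_k)=W_M+o(1)$ modulo $4\pi^2\Z$. By Lemmas \ref{lem.near} and \ref{lem.finite}, $\dist((W_M,\nu),\Sigma)\to0$ along a subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.res}]
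We apply Lemma \ref{lem.thimble} to the integral of Lemma \ref{lem.add}, with
\[
V=-\|\nabla W_M\|^{-2}\sum_k\overline{D_kW_M}\;D_k ,
\]
defined where $\nabla W_M\ne0$. By a \emph{trajectory} we mean a solution of $\dot X=\dot\gamma V$ as in that lemma, for as long as it exists in $X_M$. Along a trajectory $W(o)-W_M=\gamma$. The functions $\ell_j$ and $\nu$ start at values bounded by $C_0$, and move with speed at most $C_0/\|\nabla W_M\|$. Here $C_0$ is independent of $M$ and $\gamma$.

\emph{Choice of $\Omega_L$.} The second coordinates of the points of $\Sigma$ form finitely many classes modulo $2\pi i$. By Lemma \ref{lem.gradient} there are an interval $I$ and $\eta_0>0$, independent of $M$, such that $\|\nabla W_M\|\ge\eta_0$ whenever $\im\nu\in I+2\pi\Z$. Crossing one translate of $I$ takes time at least $\eta_0|I|/C_0$. So over any path of length at most $L$, every trajectory satisfies $|\im\nu|\le C_1(1+L)$, with $C_1$ independent of $M$, $L$ and $\gamma$. Put
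\[
\Omega_L=\{W(o)-\alpha:\ (\alpha,\beta)\in\Sigma,\ |\im\beta|\le C_1(1+L)+1\}.
\]
This is contained in a set of the form required for type $t$.

\emph{Choice of $\eta$.} Let $\gamma$ have length at most $L$ and avoid $\Omega_L$. Choose $r_0$ as in Lemma \ref{lem.thimble}. It does not depend on $M$, because $\varrho$ does not. From time $r_0$ on, the path has positive distance from $\Omega_L$. So along trajectories $(W_M,\nu)$ keeps a positive distance from $\Sigma$, independent of $M$. Lemma \ref{lem.gradient} gives $\eta>0$ such that $\|\nabla W_M\|\ge\eta$ along all trajectories, for all $M$.

\emph{Choice of $M$.} Take $M>L$ with $\pi M>C_0(1+L/\eta)$. Then $|\ell_j|$ stays below $\pi M$ by a fixed margin. The coefficients of $V$ in the fields $D_k$ are bounded by $1/\eta$, and these fields grow at most linearly. Hence each trajectory stays in a compact subset of the domain of $V$, and exists until the end of the path. Lemma \ref{lem.thimble} now applies.
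\end{proof}

\section{From flows to perturbed Gaussians}\label{sec.flows}

Take a finite directed graph, in which the edge $e$ runs from $e^-$ to $e^+$. A \emph{flow} $k$ assigns integers $k_e\ge0$ to the edges, so that at each vertex $v$ the inflow $n_v(k)=\sum_{e^+=v}k_e$ equals the outflow. For edge weights $c=(c_e)$, let $\sB(c)$ be the matrix whose $(v,v')$ entry is the total weight of the edges from $v$ to $v'$.

We sometimes attach extra \emph{sources} and \emph{sinks}. These do not count as vertices, and no balance is required at them. Write $\sP_{ss'}(c)$ for the total weight of the paths from source $s$ to sink $s'$. Then
\begin{equation}\label{eq.mac}
\sum_kc^k\,\frac{\prod_vn_v!}{\prod_ek_e!}=\frac{\exp\sum_{s,s'}\sP_{ss'}(c)}{\det(1-\sB(c))}.
\end{equation}
This form of MacMahon's master theorem is the Contraction Lemma of \cite{BV}. One contracts $\exp\sum_ec_ez_{e^-}\bar z_{e^+}$ by the rule $z_v^n\bar z_v^{n'}\mapsto\delta_{nn'}n!$, with the variables of sources and sinks set to $1$.

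Let $\cQ(k)$ be a polynomial of degree at most $2$ with rational coefficients. For a graph without sources or sinks, define the \emph{flow series}
\[
Z(c,h)=\sum_kc^k\,q^{\cQ(k)}\,\frac{\prod_v\{n_v\}!}{\prod_e\{k_e\}!}=\sum_{n\ge0}R_n(c)\,h^n .
\]
Take variables $u_e,y_e$ for each edge, and set
\[
\Theta(u,h)=e^{h\cQ(u/h)}\prod_v\Psi(n_v(u),h)\prod_e\Psi(u_e,h)^{-1}.
\]
Then $\Theta(hk,h)\in1+h\,\Q[k][[h]]$. Since $\sum_vn_v=\sum_ek_e$, equations \eqref{eq.qfact} and \eqref{eq.mac} give
\begin{equation}\label{eq.op}
Z(c,h)=\Theta(h\p_y,h)\,\frac1{\det(1-\sB(ce^y))}\Big|_{y=0}.
\end{equation}
So $R_0=1/\det(1-\sB(c))$, and each $R_n$ is a polynomial divided by a power of this determinant. In particular $\sum_nR_n(c)h^n$ makes sense for numerical weights.

\begin{theorem}{\bf (Flow series are resurgent)}\label{thm.flow}\\
Let $c_e=\exp(\pi i\rho_e+t\nu_e)$ with $\rho_e,\nu_e\in\Q$, and suppose $\det(1-\sB(c))\ne0$. Then $\sum_nR_n(c)h^n$ is resurgent of type $t$.
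\end{theorem}
\begin{proof}
Let $\C^a$ have independent coordinates $z_v,\bar z_v$, and let $\C^b$ have coordinates $u_e,y_e$. With $\cQ_2$ the quadratic part of $\cQ$, put
\[
S=\cQ_2(u)-\sum_eu_ey_e-\sum_vz_v\bar z_v+\sum_ec_ee^{y_e}z_{e^-}\bar z_{e^+},\qquad A=e^{h\cQ(u/h)-\cQ_2(u)/h}.
\]
The function $A$ is entire. Let $j$ run over the vertices and edges, with $(\ell_v,\eps_v)=(n_v(u),1)$ and $(\ell_e,\eps_e)=(u_e,-1)$. Since $G=O(x^3)$, the origin is a critical point of $W$. Its quadratic part is the sum of $\cQ_2(u)-u\cdot y$ and $-z(1-\sB(c))\bar z$, so it is nondegenerate.

In the resulting formal integral, integrating over $z,\bar z$ gives $1/\det(1-\sB(ce^y))$. Formal Fourier inversion says that
\[
\big\la\Theta(u,h)\,g(y)\,e^{-u\cdot y/h}\big\ra\doteq\Theta(h\p_y,h)\,g\,|_{y=0},
\]
as one checks on monomials $g$ by integration by parts. So up to a constant the integral equals \eqref{eq.op}.

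It remains to find the logarithmic coordinates. Take $w=(u,\zeta)$ and
\[
\zeta_v=\log z_v,\qquad\tau_{v0}=\log z_v+\log\bar z_v,\qquad\tau_{e0}=\pi i\rho_e+t\nu_e+y_e+\log z_{e^-}+\log\bar z_{e^+}.
\]
Eliminating $y$ gives
\[
S=\cQ_2(u)+\sum_eu_e(\zeta_{e^-}-\zeta_{e^+}+\pi i\rho_e+t\nu_e)+\sum_v\phi_0(n_v(u),\tau_{v0})-\sum_e\phi_0(u_e,\tau_{e0}).
\]
This has the form of Definition \ref{def.dilog}, so Theorem \ref{thm.res} applies.
\end{proof}

\section{From tangles to flows}\label{sec.tangles}

We use $U_h(\mathfrak{sl}_2)$ with its usual generators $E,F,H$, and put $\bE=\{1\}E$, $\bF=\{1\}F$, $\bK=q^{H/2}$. The $R$-matrix and its inverse are \cite{Oh}
\[
q^{H\otimes H/4}\sum_{k\ge0}q^{k(k-1)/4}\,\frac{\bE^k\otimes\bF^k}{\{k\}!},\qquad\sum_{k\ge0}(-1)^kq^{-k(k-1)/4}\,\frac{\bE^k\otimes\bF^k}{\{k\}!}\;q^{-H\otimes H/4}.
\]
The standard commutation rule for divided powers \cite{Lu}, expanded by the $q$-binomial theorem, reads
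\begin{equation}\label{eq.comm}
\frac{\bE^a}{\{a\}!}\,\frac{\bF^k}{\{k\}!}=\sum_{\substack{a=a'+j+j'\\k=k'+j+j'}}(-1)^{j'}q^{(j'-j)(2a'+2k'+j+j'-1)/4}\,\frac{\bF^{k'}}{\{k'\}!}\,\frac{\bK^{j-j'}}{\{j\}!\{j'\}!}\,\frac{\bE^{a'}}{\{a'\}!}.
\end{equation}

Take a diagram of a string link, for instance a long knot, with all crossings pointing up. Assume that all linking numbers and all writhes of strands are zero. Its universal invariant $\bZ$ is obtained by placing $R^{\pm1}$ at the crossings and powers of $\bK$ on the arcs, and multiplying along each strand \cite{Oh,BV}. Choosing the term with index $k_\chi$ at each crossing $\chi$ gives a word on each strand. The letter $\bE^{k_\chi}$ sits on the overpass and $\bF^{k_\chi}$ on the underpass.

\begin{definition}{\bf (The graph of a diagram)}\\
There is a source and a sink for each strand. Each crossing $\chi$ has two vertices $\alpha_\chi,\beta_\chi$, and we think of $\alpha_\chi$ as located at the letter $\bF^{k_\chi}$. The {\bf successor} of a letter is the first vertex $\alpha$ to its right in its word, or the sink of its strand if there is none. Each crossing has five edges:
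\begin{enumerate}
\item two parallel edges from $\alpha_\chi$ to $\beta_\chi$, with signs $+$ and $-$;
\item an edge from $\alpha_\chi$ to the successor of $\bF^{k_\chi}$, with sign $+$;
\item an edge from the source of the under-strand to $\beta_\chi$, with sign $+$;
\item a {\bf crossing edge} from $\beta_\chi$ to the successor of $\bE^{k_\chi}$, with the sign of $\chi$.
\end{enumerate}
\end{definition}

\begin{lemma}{\bf (The universal invariant as a sum over flows)}\label{lem.univ}\\
There are rational polynomials $\cQ$ of degree at most $2$ and $b_s$ of degree at most $1$ such that
\[
\bZ=\sum_k\prod_e(\sgn e)^{k_e}\;q^{\cQ(k)}\,\frac{\prod_v\{n_v\}!}{\prod_e\{k_e\}!}\;\bigotimes_s\bF^{n_s}\bK^{b_s(k)}\bE^{n_s'}.
\]
Here $n_s$ is the flow out of the source of strand $s$, and $n'_s$ is the flow into its sink.
\end{lemma}
\begin{proof}
Move the factors $q^{\pm H\otimes H/4}$ to the far left. They cancel there, by the assumption on linking numbers and writhes. Then put each word in the order $\bF,\bK,\bE$, working from left to right. A letter $\bE^{k_\chi}$ raises the current exponent $a$ of $\bE$ by $k_\chi$. At a letter $\bF^{k_\chi}$ we apply \eqref{eq.comm}. Record $j,j',a',k',k_\chi$ on the five edges of $\chi$, in the order listed. The constraints in \eqref{eq.comm} say exactly that this is a flow, with inflow $a$ at $\alpha_\chi$ and $k_\chi$ at $\beta_\chi$. The signs and factorials are as stated. All other commutations produce powers of $\bK$ with linear exponents and powers of $q$ with quadratic exponents.
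\end{proof}

Let $\bZ^{(d)}$ be the part of the sum with $\sum_\chi k_\chi=d$. It is a finite sum, since every cycle and every path from a source to a sink uses a crossing edge. We have $\bZ=\sum_d\bZ^{(d)}$ in the $h$-adic sense. To keep track of $d$, we multiply the weight of each crossing edge by a variable $\lambda$.

\begin{lemma}{\bf (The Gaussian at the trivial connection)}\label{lem.trivial}\\
Give each edge its sign as weight, multiplied by $\lambda$ for crossing edges. Then $\det(1-\sB)=1$ and $\sP=0$.
\end{lemma}
\begin{proof}
The parallel edges cancel, and without them the graph has no cycles. Each remaining path from source $s$ to sink $s'$ uses exactly one crossing edge, belonging to a crossing of $s'$ over $s$. Each such crossing gives one path. So $\sP_{ss'}$ is $\lambda$ times a linking number or a writhe.
\end{proof}

\section{Resurgence of quantum invariants}\label{sec.main}

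\subsection{Main results}

\begin{theorem}{\bf (The loop expansion)}\label{thm.knot}\\
Let $K$ be any knot in $S^3$, and let $T=e^t$ satisfy $\Delta_K(T)\ne0$. Then $J_K(T,h)$ is resurgent of type $t$. In particular, the Borel transform of the Kashaev series $J_K(1,h)$ continues along every path that avoids $\Xi+4\pi^2\Z$, for a finite set $\Xi$.
\end{theorem}

\begin{theorem}{\bf (The Ohtsuki series)}\label{thm.sphere}\\
Let $Y$ be any integral homology sphere, and let $\tau_Y$ be its Ohtsuki series, expanded in $h=\log q$. Then $\hat\tau_Y$ continues along every path that avoids $\Xi+4\pi^2\Z$, for a finite set $\Xi$.
\end{theorem}

Let $\psi=\Psi[\Li_2(e^x)]$. This is the asymptotic series of the quantum dilogarithm $(qe^x;q)_\infty$.

\begin{theorem}{\bf (Other flat connections)}\label{thm.flat}\\
Let $Q=Q_2+\pi i\rho+t\nu$ be a polynomial on $\C^n$ as in Definition \ref{def.dilog}, and let $l$ be a linear form in $(x,h)$. At any nondegenerate critical point of any branch of $Q(x)+\sum_j\Li_2(e^{x_j})$ with all $e^{x_j}\ne1$, the series
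\[
\Big\la e^{l(x,h)+Q(x)/h}\prod_j\psi(x_j,h)\Big\ra
\]
is resurgent of type $t$.
\end{theorem}

The series that Dimofte and Garoufalidis \cite{DG} attach to a nondegenerate solution of the gluing equations of a cusped manifold have this form.

\begin{proof}[Proof of Theorem \ref{thm.flat}]
Translating $x$ by an element of $2\pi i\Z^n$ changes only $\rho$, the branch and some constants. So we may assume $|\im x_j|\le\pi$ at the critical point. Near $x_j$ we have
\[
\Li_2(e^x)=-G(x)-G_0(x)-\frac{x^2}4+\pi ikx+\text{const}
\]
for some $k\in\Z$, as differentiation shows. For a quadratic polynomial $g$, the series $\Psi[g]$ is $e^{g/h}$ times an entire function. Replace each $\Psi[G_0]^{-1}$ by its integral from Lemma \ref{lem.stirling}. The result is a dilogarithmic integral with $a=0$, $\ell_j=x_j$ and $\eps_j=-1$.
\end{proof}

\subsection{Knots}

\begin{proof}[Proof of Theorem \ref{thm.knot}]
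The universal invariant of a long knot of writhe zero acts on the $N$-dimensional irreducible module $V_N$ as the scalar $J_{K,N}$. We read off this scalar on the highest weight vector, using Lemma \ref{lem.univ}. Only flows with $n_s=n'_s=0$ contribute, so we delete the source, the sink and their edges. The element $\bK$ becomes $e^{t/2}q^{-1/2}$, with $t=Nh$. The power of $q$ is absorbed into $\cQ$.

This produces a series $e^{\nu_0t}Z(c(\lambda,t),h)$. Here $c_e(\lambda,t)$ is the weight of Lemma \ref{lem.trivial} times $e^{\nu_et}$, and $\nu_0,\nu_e\in\Q$. At $t=Nh$, its coefficient of $\lambda^d$ is the contribution of $\bZ^{(d)}$. By \eqref{eq.op} and Lemma \ref{lem.trivial}, each coefficient of $t^mh^n$ is a polynomial in $\lambda$. So we may put $\lambda=1$, and we get an element of $\Q[[t,h]]$ that equals $J_{K,N}(e^h)$ at $t=Nh$, for every $N$.

These specializations determine a power series in $t$ and $h$. Comparing with \eqref{eq.loop} gives
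\[
e^{\nu_0t}R_n(c(1,t))=\frac{P_n(e^t)}{\Delta_K(e^t)^{2n+1}},
\]
first near $t=0$, and then as meromorphic functions on $\C$. For $n=0$ this says that $\det(1-\sB(c(1,t)))=e^{\nu_0t}\Delta_K(e^t)$. So Theorem \ref{thm.flow} applies whenever $\Delta_K(e^t)\ne0$.
\end{proof}

\subsection{Homology spheres}

Every integral homology sphere $Y$ is obtained by surgery, with framings $\sigma_s=\pm1$, on the closure of a string link as in Section \ref{sec.tangles}. For $\sigma=\pm1$, let $\cL_\sigma$ be the formal Gaussian average in $N$. It sends $N^{2j}$ to $(2j-1)!!\,(-2\sigma/h)^j$ and odd powers to $0$, so that $\cL_\sigma(q^{bN/2})=q^{-\sigma b^2/4}$. Traces on $V_N$ lie in $\Q[N][[h]]$, and we put
\[
\vartheta_\sigma(\mathbf x)=\cL_\sigma\big(\{N\}\tr_{V_N}\mathbf x\big)
\]
whenever this converges termwise. The surgery formula for the Ohtsuki series \cite{Le,Oh} is
\begin{equation}\label{eq.surgery}
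\tau_Y=\Big(\bigotimes_s\frac{\vartheta_{\sigma_s}(\bK\,\cdot\,)}{\vartheta_{\sigma_s}(\bK)}\Big)(\bZ).
\end{equation}
These functionals are essentially the twist forms of Habiro and L\^e \cite{HaL}.

\begin{lemma}{\bf (Surgery on ordered monomials)}\label{lem.twist}
\[
\vartheta_\sigma(\bF^n\bK^b\bE^{n'})=2\,\delta_{nn'}\,(-\sigma)^{n+1}\,\{n\}!\;q^{nb/2-\sigma(b^2+n+1)/4}.
\]
\end{lemma}
\begin{proof}
The trace vanishes unless $n=n'$. Call the value in that case $\vartheta_n(b)$, and treat $b$ as a variable. For $n=0$ use $\tr_{V_N}\bK^b=\{bN\}/\{b\}$. For $n>0$ move one $\bE$ around the trace, and use $\bE\bF^n=\bF^n\bE+\{n\}\bF^{n-1}\{H-n+1\}$ and $\bE\bK^b=q^{-b}\bK^b\bE$. This gives
\[
(1-q^{-b})\,\vartheta_n(b)=\{n\}\big(q^{(1-n)/2}\vartheta_{n-1}(b+1)-q^{(n-1)/2}\vartheta_{n-1}(b-1)\big),
\]
and the formula follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sphere}]
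We first show that \eqref{eq.surgery} can be applied to $\sum_d\bZ^{(d)}$ term by term. Give $h$ degree $2$, and give $E,F,H,N$ degree $-1$. The \emph{order} of a series is the lowest degree of its ordered monomials. The matrix entries of $E,F,H$ on $V_N$ are integers or quantum integers, linear in $N$ and in the index of the basis vector. So a trace lowers the order by at most $1$. The average $\cL_\sigma$ preserves degrees. It therefore suffices to show that the order of $\bZ^{(d)}$ tends to infinity with $d$.

Treat ordered monomials as products of commuting symbols. By Lemma \ref{lem.univ}, \eqref{eq.qfact} and \eqref{eq.mac},
\[
\sum_d\lambda^d\bZ^{(d)}=\prod_s\bK_s^{b_s(0)}\;\Theta(h\p_y,h)\,\frac{\exp\big(h^{-1}\sum_{s,s'}\bF_s\sP_{ss'}\bE_{s'}\big)}{\det(1-\sB)}\Big|_{y=0}.
\]
Here the weights are those of Lemma \ref{lem.trivial}, multiplied by $e^{y_e}$ and by powers of the $\bK_s$. By that lemma, $1/\det(1-\sB)$ and $\sP$ are power series in the $y_e$ and $hH_s$ with coefficients in $\Q[\lambda]$, and $\sP$ has no constant term.

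Give $y_e$ degree $1$. Then $\bE_s$, $\bF_s$, $hH_s$ and $h\p_{y_e}$ have order $1$, so the argument of the exponential has positive order. The operator $\log\Theta(h\p_y,h)$ is the sum of terms of positive degree and of $h\cQ_2(\p_y)$, which preserves degrees and is locally nilpotent. So in each degree the right side has finitely many monomials, with coefficients polynomial in $\lambda$. Hence only finitely many $d$ contribute to each degree, as required.

Now apply Lemma \ref{lem.twist} to the sum in Lemma \ref{lem.univ}. For each strand it forces $n_s=n_s'$, and contributes $(-\sigma_s)^{n_s}\{n_s\}!$ times a power of $q$ with quadratic exponent. The result is a flow series. Its graph is obtained by merging the source and sink of each strand into a new vertex, and multiplying the weights of the outgoing edges by $-\sigma_s$. By the Schur complement formula and Lemma \ref{lem.trivial}, its determinant is
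\[
\det(1-\sB)\,\det\big(1+\mathrm{diag}(\sigma_s)\,\sP\big)=1
\]
for all $\lambda$. So its coefficients $R_n$ are polynomials in $\lambda$, and $\tau_Y$ is its value at $\lambda=1$. All weights are then $\pm1$, and Theorem \ref{thm.flow} applies with $t=0$.
\end{proof}

\subsection{A closer look at the singularities}

For the Kashaev and Ohtsuki series we have $t=0$ and $W(o)=0$. The proof shows that, apart from $0$, the singularities lie among the values of $-\cA$ on the sets $Z_\iota$. The imaginary parts of these values are sums of signed volumes of ideal hyperbolic tetrahedra. Let $\mathcal D(z)=\im\Li_2(z)+\log|z|\arg(1-z)$ be the Bloch--Wigner function, the signed volume of the tetrahedron of shape $z$.

\begin{lemma}{\bf (Heights of the towers)}\\
If $t=0$, then $\im\cA=\sum_{j:\,\iota_j=0}\eps_j\,\mathcal D(e^{-x_j})$ on $Z_\iota$.
\end{lemma}
\begin{proof}
A real quadratic form plus an imaginary linear form $g(X)$ satisfies $\im g=\sum_i\re X_i\,\im\p_ig$. Apply this to $g=Q+\sum_j\eps_jp_j\ell_j$ and use \eqref{eq.E}. This gives $\im\cA=\sum_j\eps_j(\im\kappa(x_j,p_j)+\re p_j\im x_j)$. On $\Lambda_0$ the bracket equals $\mathcal D(e^{-x_j})$, by \eqref{eq.kappa} and real analytic continuation. On a line the bracket is constant, and it vanishes because $\mathcal D$ tends to $0$ along the corresponding end.
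\end{proof}

We close with three questions that our argument does not settle.
\begin{enumerate}
\item Is every actual singularity the Chern--Simons invariant of a flat $SL_2(\C)$ connection, as conjectured in \cite{Ga}, or do degenerate solutions contribute new values?
\item Does the Borel transform grow at most exponentially along rays? Our integrals grow in dimension with the length of the path, and we have not estimated the volume of the thimble.
\item For a hyperbolic knot, is the complex volume always an actual singularity of the Borel transform of the Kashaev series?
\end{enumerate}

\end{document}
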